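# Uniformly rectifiable sets have Lipschitz parametrizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** David and Semmes proved in 1991 that every uniformly rectifiable set of dimension $d$ in $\mathbb R^n$ lies in the image of a map $\mathbb R^d\to\mathbb R^{n+1}$ that is regular with respect to an $A_1$ weight. Such a map need not be Lipschitz. We remove both the weight and the extra dimension: every uniformly rectifiable set lies in the image of a single regular Lipschitz map $\mathbb R^d\to\mathbb R^n$. We also prove that an Ahlfors regular metric space is uniformly rectifiable if and only if it is a regular image of a closed subset of $\mathbb R^d$. The proof reproduces the Krandel–Schul iteration of big pieces inside the parameter space, with no loss of constants between generations.

## 1. Introduction

Fix an integer $d\ge1$. We write $|x-y|$ for the distance in any metric space, and $B(x,r)$ for the closed ball.

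A complete metric space $X$ with more than one point is *$d$-regular* if $\mu=\mathcal H^d$ satisfies, for every $x\in X$,
$$\mu(B(x,r))\le C_0r^d\quad(r>0),\qquad \mu(B(x,r))\ge C_0^{-1}r^d\quad(0<r<\operatorname{diam}X).$$
It is *uniformly rectifiable* (UR) if, in addition, every ball of radius $r<\operatorname{diam}X$ contains a set of measure at least $C_0^{-1}r^d$ that is a $C_0$-Lipschitz image of a subset of $B(0,r)\subset\mathbb R^d$. For subsets of $\mathbb R^n$ this is the usual notion [DS91, DS93]. We call $d$ and $C_0$ *the data*.

A map $f$ from a set $Z\subset\mathbb R^d$ to a metric space is *regular* with constant $C$ if it is $C$-Lipschitz and the preimage of every ball of radius $r$ can be covered by at most $C$ balls of radius $r$. This notion goes back to David [D88].

For $d=1$, a $1$-regular subset of $\mathbb R^n$ is UR exactly when it lies in a regular curve. We prove the same statement for every $d$.

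### Previous results

The best general parametrization theorem is due to David and Semmes [DS91, condition (C7)]. It says that a $d$-regular set $E\subset\mathbb R^n$ is UR if and only if there are an $A_1$ weight $\omega$ on $\mathbb R^d$ and a map $z:\mathbb R^d\to\mathbb R^{n+1}$ with $E\subset z(\mathbb R^d)$ and
$$|\nabla z|\le C\omega^{1/d},\qquad \int_{z^{-1}(B(y,r))}\omega\le Cr^d. \tag{1.1}$$
Regular maps correspond to $\omega\equiv1$. The weight produced by that construction is in general unbounded, and the parametrization is not Lipschitz (see also the discussion in [DT]).

To my knowledge, it has remained open for $d\ge2$ whether the weight can be removed, and even whether a bounded UR set lies in one Lipschitz image of a cube. Badger [B19, Problem 3.9] asks more generally for sufficient conditions for a set to lie in such an image. The known results nearest to this question are of three kinds.

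* **Small sets.** Balka and Keleti [BaK] proved that a compact metric space of upper Minkowski dimension less than $d$ is a Lipschitz image of a subset of $[0,1]^d$. The square packing criterion of Badger and Schul [BS] (see also [B26]) reaches dimension $d$, but only for sets of zero $\mathcal H^d$ measure.
* **Flat sets, or pieces of sets.** David and Toro [DT] obtain bi-Lipschitz parametrizations under flatness and pointwise summability hypotheses. Schul [Sch] and Bate, Hyde and Schul [BHS] characterize UR metric spaces by big bi-Lipschitz pieces and by multiscale conditions.
* **Unparametrized supersets.** By Krandel and Schul [KS], a UR set lies in a $d$-regular set with big pieces of Lipschitz graphs. By Hyde, Villa and Violo [HVV], a bounded UR subset of $\mathbb R^n$ lies in a $d$-regular subset of $\mathbb R^{n+1}$ that supports a Poincaré inequality.

### New results

**Theorem A.** *Let $1\le d<n$. A $d$-regular set $E\subset\mathbb R^n$ is uniformly rectifiable if and only if there is a regular map $g:\mathbb R^d\to\mathbb R^n$ with $E\subset g(\mathbb R^d)$. The constant of $g$ depends only on the data, and not on $n$. The same holds with $\mathbb R^n$ replaced by any real Banach space of dimension greater than $d$.*

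Thus (1.1) holds with $\omega\equiv1$ and with target $\mathbb R^n$, even in codimension one. Theorem A follows from the next two results.

**Theorem B.** *A $d$-regular metric space $X$ is uniformly rectifiable if and only if there are a closed set $Z\subset\mathbb R^d$ and a regular surjection $f:Z\to X$. The constant of $f$ depends only on the data.*

**Theorem C.** *Let $Z\subset\mathbb R^d$ be closed and nonempty, and let $Y$ be a real Banach space with $\dim Y>d$. Every regular map $f:Z\to Y$ extends to a regular map $g:\mathbb R^d\to Y$. The constant of $g$ depends only on $d$ and the constant of $f$.*

In particular, the big piece in the definition of uniform rectifiability can always be taken to be the whole ball.

**Corollary D.** *Every ball of radius $r$ in a UR metric space is a $C$-Lipschitz image of a compact subset of $[0,r]^d$. Every bounded UR set $E\subset\mathbb R^n$ lies in the image of a $(C\operatorname{diam}E)$-Lipschitz map $[0,1]^d\to\mathbb R^n$. Here $C$ depends only on the data.*

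"Regular" cannot be improved to "bi-Lipschitz" in Theorem A. The union of two distinct intersecting $d$-planes is UR, but by invariance of domain it lies in no bi-Lipschitz image of $\mathbb R^d$.

### Method

The starting point is the idea of Krandel and Schul [KS]. Take a big piece, decompose the remainder into Whitney cubes, take a big piece in each of these, and repeat. The pieces are separated at their own scales, and the uncovered measure decays geometrically. Krandel and Schul use this to build a superset. We use it to build a copy of the configuration in $\mathbb R^d$.

The difficulty is that a direct construction loses a constant factor in each generation. To prevent this, we reserve for each Whitney cube $R$ a Euclidean box of side *exactly* $\ell(R)$. The next generation is then inserted by a translation.

There is enough volume for these boxes in total. There need not be enough locally, because many sheets of the set can crowd together. Section 2 constructs a bi-Lipschitz map that moves the spare volume to where it is needed. Section 3 carries out one generation, Section 4 assembles all generations, and Section 5 proves Theorem C.

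Throughout, $I=[0,1]^d$, $|A|$ is the Lebesgue measure of a set $A$, and $J\Phi=\det D\Phi$.

## 2. Redistributing volume

A Jacobian cannot in general be prescribed by a bi-Lipschitz map [BuK, McM], but we need only an inequality. Fischer and Kneuss [FK] solved the Jacobian inequality in the plane, using a covering theorem specific to two dimensions; see also [BSS]. We replace that covering theorem by a duality argument that works in every dimension. The use of positivity together with a weak type $(1,1)$ bound is in the spirit of De Philippis and Rindler [DPR].

**Lemma 2.1.** *There is $\tau=\tau(d)>0$ with the following property. For every compact $A\subset I$ with $|A|\le\frac12$, there is a smooth $2$-bi-Lipschitz diffeomorphism $\Psi$ of $\mathbb R^d$ such that*
$$\Psi(I)=I,\qquad J\Psi\ge\tfrac12\ \text{ everywhere},\qquad J\Psi\ge1+\tau\ \text{ on }A.$$

*Proof.* Assume $A\neq\emptyset$. Give $\mathbb T=(\mathbb R/2\mathbb Z)^d$ its Haar probability measure. Let $A^*\subset\mathbb T$ be the union of the images of $A$ under the $2^d$ maps $\iota=\operatorname{diag}(\pm1,\dots,\pm1)$. It is compact and has measure at most $\frac12$. For a smooth $v:\mathbb T\to\mathbb R^d$, put $\|Dv\|=\max_{j,k}\sup|\partial_jv_k|$.

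We claim that, for $C_1=C_1(d)$ large enough, there is a smooth $v$ with
$$\|Dv\|\le C_1,\qquad \operatorname{div}v>1\ \text{ on }A^*. \tag{2.1}$$

Suppose not. Then the symmetric convex set $\{\operatorname{div}v|_{A^*}:\|Dv\|\le C_1\}$ is disjoint from the open convex set $\{u\in C(A^*):\min u>1\}$. By Hahn–Banach, a nonzero measure $\nu$ on $A^*$ separates them. Choose its sign so that it is bounded below on the second set. Then $\nu\ge0$, and we normalize it to be a probability measure. The separation gives
$$\Big|\int\operatorname{div}v\,d\nu\Big|\le C_1^{-1}\|Dv\|\qquad\text{for all smooth }v.$$
By Hahn–Banach again, there are measures $m_{jk}$ on $\mathbb T$ with $\sum\|m_{jk}\|\le C_1^{-1}$ and
$$\int\operatorname{div}v\,d\nu=\sum_{j,k}\int\partial_jv_k\,dm_{jk}.$$
Testing with $v=\nabla e^{-i\pi\xi\cdot x}$ gives
$$\hat\nu(\xi)=\sum_{j,k}\frac{\xi_j\xi_k}{|\xi|^2}\,\hat m_{jk}(\xi)\qquad(\xi\in\mathbb Z^d\setminus\{0\}).$$

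Let $P_{jk}$ be the Fourier multiplier with symbol $\xi_j\xi_k/|\xi|^2$, taken to be $0$ at $\xi=0$. By classical Calderón–Zygmund theory it is of weak type $(1,1)$ on $\mathbb T$. Choose a smooth probability density $\psi$, supported so close to $0$ that $\nu*\psi$ vanishes on a set of measure at least $\frac14$. We have
$$\nu*\psi-1=\sum_{j,k}P_{jk}(m_{jk}*\psi).$$
The left side equals $-1$ on that set. The weak type bound therefore gives $\frac14\le C(d)/C_1$, which is false for large $C_1$. This proves (2.1).

Replace $v$ by the average of the $2^d$ fields $\iota v(\iota x)$. Since $A^*$ is invariant under each $\iota$, this preserves (2.1). Viewed as a periodic field on $\mathbb R^d$, the new field satisfies $v_j(x)=0$ whenever $x_j\in\mathbb Z$.

Put $\Psi=\mathrm{id}+2\tau v$. Then $J\Psi=1+2\tau\operatorname{div}v+O_d(\tau^2)$. For small $\tau=\tau(d)$, the map $\Psi$ is thus a $2$-bi-Lipschitz diffeomorphism with the stated Jacobian bounds. With the other variables fixed, $x_j\mapsto\Psi_j(x)$ is strictly increasing and fixes $0$ and $1$. Hence $\Psi(I)=I$. ∎

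We now iterate, in the manner of [FK].

**Proposition 2.2.** *Let $\rho:I\to[0,K]$ be measurable, with $\int\rho\le\frac14$. There is a $\Lambda$-bi-Lipschitz homeomorphism $\Phi$ of $\mathbb R^d$, with $\Lambda=\Lambda(d,K)$, such that $\Phi(I)=I$ and*
$$|\Phi(A)|\ge\int_A\rho\qquad\text{for every compact }A\subset I.$$

*Proof.* First let $\rho$ be continuous. Put $\Phi_0=\mathrm{id}$. Given a smooth diffeomorphism $\Phi_k$ with $J\Phi_k>0$ and $\Phi_k(I)=I$, let
$$A_k=\Phi_k\big(\{x\in I:J\Phi_k(x)\le2\rho(x)\}\big).$$
This set is compact, and $|A_k|\le2\int\rho\le\frac12$. Let $\Psi_k$ be given by Lemma 2.1 for $A_k$, and put $\Phi_{k+1}=\Psi_k\circ\Phi_k$.

If $J\Phi_k(x)>2\rho(x)$, then $J\Phi_{k+1}(x)\ge\rho(x)$. Otherwise $J\Phi_{k+1}(x)\ge(1+\tau)J\Phi_k(x)$. By induction,
$$J\Phi_k\ge\min\{\rho,(1+\tau)^k\}\quad\text{on }I.$$
Take the first $k$ with $(1+\tau)^k\ge K$, and put $\Phi=\Phi_k$ and $\Lambda=2^k$.

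For general $\rho$, mollification gives continuous functions $\rho_i\to\rho$ in $L^1(I)$ with the same bounds. Let $\Phi^{(i)}$ be the corresponding maps. Along a subsequence, they and their inverses converge locally uniformly. The limit $\Phi$ is a $\Lambda$-bi-Lipschitz homeomorphism with $\Phi(I)=I$. For compact $A$, every neighbourhood of $\Phi(A)$ eventually contains $\Phi^{(i)}(A)$. Hence $|\Phi(A)|\ge\limsup|\Phi^{(i)}(A)|\ge\int_A\rho$. ∎

## 3. One generation

In this section and the next, $X$ is UR. Constants $C$, and those implicit in $\approx$, depend only on the data.

### Cubes and big pieces

We use two known results. The first is the existence of dyadic cubes, in the form of [KRS, Theorem 2.1] after reindexing. There are nested Borel partitions $\mathcal D_k$ of $X$, for $k\in\mathbb Z$, and an absolute constant $a\in(0,1)$, such that each $Q\in\mathcal D_k$ has a centre $x_Q$ with
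$$B(x_Q,a\ell(Q))\subset Q,\qquad\operatorname{diam}Q\le\ell(Q):=4^{-k}. \tag{3.1}$$
Cubes of different levels are regarded as different. We use only cubes with $\ell(Q)\le\operatorname{diam}X$. For these, $\overline Q$ is compact and $\mu(Q)\approx\ell(Q)^d$.

The second is Schul's theorem [Sch, Corollary 1.2] that a UR metric space has big pieces of bi-Lipschitz images of subsets of $\mathbb R^d$. It gives $\theta\in(0,1)$ and $L_0\ge1$, depending only on the data, such that every cube $R$ has a compact set $G_R$ and an $L_0$-bi-Lipschitz embedding $\varphi_R$ with
$$G_R\subset B\big(x_R,\tfrac a4\ell(R)\big),\qquad\mu(G_R)\ge\theta\mu(R),\qquad\varphi_R:G_R\to B(0,L_0\ell(R))\subset\mathbb R^d. \tag{3.2}$$

Given a cube $Q$, a nonempty compact set $F\subset\overline Q$, and $0<\eta\le\frac12$, let $\mathcal W_\eta(F)$ be the family of maximal subcubes $R$ of $Q$ with $\ell(R)\le\eta\operatorname{dist}(R,F)$. These cubes partition $Q\setminus F$, and $Q$ is not among them. By maximality,
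$$\ell(R)/\eta\le\operatorname{dist}(x,F)\le6\ell(R)/\eta\qquad(R\in\mathcal W_\eta(F),\ x\in\overline R). \tag{3.3}$$

### Making room for the Whitney cubes

The essential point in the next lemma is that $\varepsilon_0$ does not depend on $L$.

**Lemma 3.1.** *There is $\varepsilon_0>0$, depending only on the data, with the following property. Let $Q$ be a cube, and let $F_0\subset\overline Q$ be a compact set with an $L$-bi-Lipschitz embedding into $\mathbb R^d$. Let $\delta\in(0,1)$ and $b>0$ satisfy*
$$(1+\delta)\mu(Q\setminus F_0)<\mu(Q),\qquad b^d\mu(Q\setminus F_0)\le\varepsilon_0\mu(Q).$$
*Then there are $\eta\in(0,\frac12]$ and $M\ge1$, depending only on the data and $L,\delta,b$, a nonempty compact set $F\subset F_0$, and an $M$-bi-Lipschitz embedding*
$$h:S:=F\cup\{x_R:R\in\mathcal W_\eta(F)\}\longrightarrow\ell(Q)I,$$
*such that:*

1. *$\mu(Q\setminus F)\le(1+\delta)\mu(Q\setminus F_0)$;*
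2. *the balls $B(h(x_R),b\ell(R))$, for $R\in\mathcal W_\eta(F)$, are pairwise disjoint subsets of $\ell(Q)I\setminus h(F)$.*

*Proof.* Rescale so that $\ell(Q)=1$. Note that $F_0\ne\emptyset$.

**Step 1: make holes in $F_0$.** For $P\in\mathcal W_{1/2}(F_0)$, let $p_P\in F_0$ be a point nearest to $x_P$. Obtain $F$ by deleting from $F_0$ the open balls of centre $p_P$ and radius $\gamma\ell(P)$. The deleted measure is at most
$$C\gamma^d\sum_P\ell(P)^d\le C\gamma^d\mu(Q\setminus F_0).$$
Fix $\gamma\in(0,1)$, depending on $\delta$ and the data, so that (1) holds. Then $F$ is compact and nonempty.

Put $t=\operatorname{dist}(\cdot,F)$ and $\kappa=\gamma/24$. We claim that every $x\in Q\setminus F$ has a point $q(x)\in F_0$ with
$$|x-q(x)|\le2t(x),\qquad t(q(x))\ge\kappa t(x). \tag{3.4}$$
If $\operatorname{dist}(x,F_0)\le t(x)/2$, take a nearest point of $F_0$. Otherwise $x$ lies in some $P\in\mathcal W_{1/2}(F_0)$, and (3.3) gives $t(x)/24\le\ell(P)\le t(x)/2$. Then $q(x)=p_P$ works, because
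$$|x-p_P|\le2\ell(P)+\operatorname{dist}(x,F_0)\le 2t(x),\qquad t(p_P)\ge\gamma\ell(P).$$

**Step 2: assign each Whitney cube to a hole.** After scaling and translating the given embedding, we have $\varphi:F_0\to[\frac14,\frac34]^d$ with
$$|x-y|/L'\le|\varphi(x)-\varphi(y)|\le|x-y|/4,\qquad L'=4L^2.$$
Let $\mathcal V$ be the family of maximal closed dyadic cubes $V\subset\mathbb R^d$ with $\operatorname{diam}V\le\operatorname{dist}(V,\varphi(F))$. They have disjoint interiors and cover $\mathbb R^d\setminus\varphi(F)$. For $z\in V$ we have
$$\operatorname{diam}V\le\operatorname{dist}(z,\varphi(F))\le4\operatorname{diam}V.$$

For now let $\eta\in(0,\frac12]$ be arbitrary. For $R\in\mathcal W_\eta(F)$, put $t_R=t(x_R)$ and choose $V(R)\in\mathcal V$ containing $\varphi(q(x_R))$. By (3.4),
$$\frac{\kappa t_R}{4L'}\le\operatorname{diam}V(R)\le t_R. \tag{3.5}$$
Also $\operatorname{diam}V(R)\le\operatorname{diam}\varphi(F_0)\le\frac14$, so $V(R)\subset I$.

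Let $\mathcal R(V)=\{R:V(R)=V\}$. For $R\in\mathcal R(V)$, the points $q(x_R)$ are within $L'\operatorname{diam}V$ of each other, and $R\subset B(q(x_R),3t_R)$. By (3.5), these disjoint cubes $R$ lie in one ball of radius $13L'\kappa^{-1}\operatorname{diam}V$. Hence
$$\sum_{R\in\mathcal R(V)}\ell(R)^d\le C(L'/\kappa)^d|V|. \tag{3.6}$$
By (3.3) and (3.5), each of them has $\ell(R)\ge\eta\operatorname{diam}V/6$. So $\mathcal R(V)$ is finite.

**Step 3: enlarge the holes.** Let $m_R$ be the volume of a ball of radius $2b\ell(R)$ in $\mathbb R^d$. Let $V^*$ be the closed cube concentric with $V$ of half the side length. Define
$$\rho=\sum_{V\in\mathcal V}\Big(\sum_{R\in\mathcal R(V)}m_R\Big)\frac{\mathbf 1_{V^*}}{|V^*|}.$$
This function vanishes outside $I$, and
$$\int\rho=\sum_Rm_R\le Cb^d\mu(Q\setminus F)\le C\varepsilon_0.$$
Fix $\varepsilon_0$ so that the right side is at most $\frac14$.

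By (3.6), $\rho\le K$, where $K$ depends on the data and $L,\delta,b$, but **not on $\eta$**. Let $\Lambda=\Lambda(d,K)$ be as in Proposition 2.2. Now fix $\eta$ so small that
$$16\sqrt d\,\Lambda bL'\eta<\kappa. \tag{3.7}$$
Let $\Phi$ be the map that Proposition 2.2 gives for the resulting $\rho$. Then, for each $V$,
$$|\Phi(V^*)|\ge\sum_{R\in\mathcal R(V)}m_R. \tag{3.8}$$

**Step 4: pack the balls.** List each $\mathcal R(V)$ in order of nonincreasing size. Successively choose $y_R\in\Phi(V^*)$ outside the balls $B(y_{R'},2b\ell(R'))$ of all earlier cubes $R'$. This is possible by (3.8). The balls $B(y_R,b\ell(R))$, for $R\in\mathcal R(V)$, are then pairwise disjoint.

By (3.3), (3.5) and (3.7), $\Lambda b\ell(R)$ is less than a quarter of the side of $V$. Therefore
$$B(y_R,b\ell(R))\subset\Phi(\operatorname{int}V)\subset I\setminus\Phi(\varphi(F)).$$
In particular, balls belonging to different cubes $V$ are disjoint. Define $h=\Phi\circ\varphi$ on $F$, and $h(x_R)=y_R$. This gives (2).

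**Step 5: $h$ is bi-Lipschitz.** For $x\in F$ put $\ell_x=0$ and $q(x)=x$. For $x=x_R$ put $\ell_x=\ell(R)$. By (3.3)–(3.5), every $x\in S$ satisfies
$$|x-q(x)|\le12\ell_x/\eta,\qquad|h(x)-\Phi(\varphi(q(x)))|\le6\Lambda\ell_x/\eta.$$
Since $\Phi\circ\varphi$ is bi-Lipschitz on $F_0$, for $x,y\in S$ we obtain
$$|h(x)-h(y)|\le M'(|x-y|+\ell_x+\ell_y),\qquad|x-y|\le M'(|h(x)-h(y)|+\ell_x+\ell_y),$$
where $M'$ depends only on $\Lambda,L',\eta$. For distinct $x,y\in S$, (3.1) and (2) give
$$|x-y|\ge a\max\{\ell_x,\ell_y\},\qquad|h(x)-h(y)|\ge b(\ell_x+\ell_y). \tag{3.9}$$
These inequalities absorb the terms $\ell_x+\ell_y$. ∎

### Very big pieces

We first use Lemma 3.1 with a small $b$, to run finitely many rounds of the Krandel–Schul iteration. The conclusion is of a known type (see [DS91] for subsets of $\mathbb R^n$), and we include the proof for completeness.

**Lemma 3.2.** *For each $m\ge0$ there is $L_m$, depending only on $m$ and the data, with the following property. Every cube $Q$ has a compact set $F_m\subset\overline Q$ that admits an $L_m$-bi-Lipschitz embedding into $\mathbb R^d$ and satisfies*
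$$\mu(Q\setminus F_m)\le(1-\theta)(1-\theta^2)^m\mu(Q).$$

*Proof.* For $m=0$ take $G_Q$. Given $F_m$, apply Lemma 3.1 to it with $\delta=\theta$ and $b=\varepsilon_0^{1/d}$. This gives $F,\eta,M,h$. Put
$$F_{m+1}=F\cup\bigcup_{R\in\mathcal W_\eta(F)}G_R.$$
This set is compact, by (3.3) and because only finitely many $R$ exceed any given size. Moreover,
$$\mu(Q\setminus F_{m+1})\le(1-\theta)\mu(Q\setminus F)\le(1-\theta^2)\mu(Q\setminus F_m).$$

Define $\psi=h$ on $F$, and $\psi=h(x_R)+\frac a{4L_0M}\varphi_R$ on $G_R$. This map is uniformly bi-Lipschitz on each $G_R$.

For the remaining pairs of points, write $x^*=x$ if $x\in F$, and $x^*=x_R$ if $x\in G_R$. If $x^*\ne y^*$, then (3.2) and (3.9) give
$$|x-x^*|\le\tfrac14|x^*-y^*|,\qquad|\psi(x)-h(x^*)|\le\tfrac14|h(x^*)-h(y^*)|,$$
and likewise for $y$. So $|x-y|$ is within a factor $2$ of $|x^*-y^*|$, and $|\psi(x)-\psi(y)|$ is within a factor $2$ of $|h(x^*)-h(y^*)|$. Thus $\psi$ is bi-Lipschitz, with a constant depending only on $L_m$ and the data. ∎

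Now fix $m$ with $(2\sqrt d)^d(1-\theta^2)^m\le\varepsilon_0$. Applying Lemma 3.1 to $F_m$ with $\delta=\theta$ and $b=2\sqrt d$ gives the statement that we will iterate infinitely often.

**Proposition 3.3.** *There are $\eta\in(0,\frac12]$ and $M\ge1$, depending only on the data, such that every cube $Q$ has a nonempty compact set $F_Q\subset\overline Q$ and an $M$-bi-Lipschitz embedding*
$$h_Q:S_Q:=F_Q\cup\{x_R:R\in\mathcal W_\eta(F_Q)\}\longrightarrow\ell(Q)I$$
*for which the balls $B(h_Q(x_R),2\sqrt d\,\ell(R))$ are pairwise disjoint subsets of $\ell(Q)I\setminus h_Q(F_Q)$.*

## 4. Proof of Theorem B

**Proposition 4.1.** *For every cube $Q_0$ there are a compact set $Z\subset\ell(Q_0)I$ and a regular surjection $f:Z\to\overline{Q_0}$, with constant depending only on the data.*

*Proof.* Call the cubes of $\mathcal W_\eta(F_Q)$ the *successors* of $Q$. Let $\mathcal T$ be the tree generated from $Q_0$ by taking successors.

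**Construction.** Put $c_{Q_0}=0$. Once $c_Q\in\mathbb R^d$ is defined, put
$$I_Q=c_Q+\ell(Q)I,\qquad H_Q=c_Q+h_Q,\qquad Z_Q=H_Q(F_Q),$$
and put $c_R=H_Q(x_R)$ for each successor $R$ of $Q$.

We have $I_R\subset B(c_R,\sqrt d\,\ell(R))$. So the boxes of the successors of $Q$ are pairwise disjoint subsets of $I_Q\setminus Z_Q$, and the sets $Z_Q$ are pairwise disjoint. Define
$$Z^\circ=\bigcup_{Q\in\mathcal T}Z_Q,\qquad f=H_Q^{-1}\ \text{ on }Z_Q.$$
A point of $Z_P$ lies in $I_Q$ exactly when $Q$ belongs to the finite chain in $\mathcal T$ from $Q_0$ to $P$. In particular, $f(Z^\circ\cap I_Q)\subset\overline Q$.

For $z\in Z^\circ\cap I_Q$, define a point $\pi_Q(z)\in S_Q$ and a number $\ell_Q(z)$ by
$$(\pi_Q(z),\ell_Q(z))=\begin{cases}(f(z),0)&\text{if }z\in Z_Q,\\(x_R,\ell(R))&\text{if }z\in I_R\text{ for a successor }R\text{ of }Q.\end{cases}$$
Then
$$|z-H_Q(\pi_Q(z))|\le\sqrt d\,\ell_Q(z),\qquad|f(z)-\pi_Q(z)|\le\ell_Q(z). \tag{4.1}$$

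**The Lipschitz bound.** Let $z\ne z'$ be points of $Z^\circ$. Let $Q$ be the last cube of $\mathcal T$ whose box contains both. Then $\pi_Q(z)\neq\pi_Q(z')$, so Proposition 3.3 gives
$$\Delta:=|H_Q(\pi_Q(z))-H_Q(\pi_Q(z'))|\ge2\sqrt d\,(\ell_Q(z)+\ell_Q(z')).$$
By (4.1), $|z-z'|\ge\Delta/2$ and $|f(z)-f(z')|\le(M+1)\Delta$. Thus $f$ is $2(M+1)$-Lipschitz. Only one generation enters this estimate.

**Preimages of balls.** Let $B=B(x,r)$. We may assume $r<\ell(Q_0)$, since otherwise $C$ balls of radius $r$ cover $I_{Q_0}$. Call $Q\in\mathcal T$ *terminal* if $\ell(Q)>r$ and $B$ meets either $F_Q$ or the closure of a successor $R$ of $Q$ with $\ell(R)\le r$.

Every $z\in Z^\circ$ with $f(z)\in B$ lies in the box of a terminal cube. Indeed, take the last cube of size greater than $r$ in the chain of $z$.

Let $Q$ be terminal. By (3.3),
$$\operatorname{dist}(\cdot,F_Q)\le6r/\eta+2r\le7r/\eta\quad\text{on }B.$$
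By (3.3) again, every successor of $Q$ whose closure meets $B$ has size at most $7r$. Hence each $z\in Z^\circ\cap I_Q$ with $f(z)\in B$ has $\ell_Q(z)\le7r$ and $\pi_Q(z)\in B(x,8r)$. By (4.1),
$$\operatorname{diam}\big(Z^\circ\cap I_Q\cap f^{-1}(B)\big)\le(16M+14\sqrt d)\,r. \tag{4.2}$$

The maximal terminal cubes are pairwise disjoint in $X$. Each meets $B(x,2r)$, and therefore has a subcube of size in $(r/4,r]$ contained in $B(x,3r)$. By $d$-regularity there are at most $C$ of them. Their boxes contain the boxes of all terminal cubes. So (4.2) shows that $Z^\circ\cap f^{-1}(B)$ is covered by $C$ balls of radius $r$.

**Passing to the closure.** Since $X$ is complete, $f$ extends to a Lipschitz map on the compact set $Z=\overline{Z^\circ}$. The extension is regular, because $f^{-1}(B(x,r))$ lies in the closure of $Z^\circ\cap f^{-1}(B(x,2r))$.

Each point of $Q_0$ lies either in some $F_Q$ with $Q\in\mathcal T$, or in arbitrarily small cubes of $\mathcal T$. Since every $F_Q$ is nonempty, $f(Z^\circ)=\bigcup_{Q\in\mathcal T}F_Q$ is dense in $\overline{Q_0}$. By compactness, $f(Z)=\overline{Q_0}$. ∎

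*Proof of Theorem B.* Let $X$ be UR. If $X$ is bounded, rescale so that $\operatorname{diam}X=1$. Fix $o\in X$, and put
$$X_0=B(o,16),\qquad X_k=\{x:4^{k+1}<|x-o|\le4^{k+2}\}\quad(k\ge1).$$
There is an integer $N$, depending only on the data, such that at most $N$ cubes of size $4^k$ meet $X_k$. Label them $Q_{k,j}$, with $0\le j<N$. On $\overline{Q_{k,j}}$ we have $|x-o|\le17\cdot4^k$. If $k\ge1$, we also have $|x-o|\ge3\cdot4^k$ there.

Apply Proposition 4.1 to each $Q_{k,j}$, and translate its domain by $4^k(2N+2j)$ in the first coordinate direction. Let $Z$ be the union of the translated domains. This union is locally finite, so $Z$ is closed. Two distinct domains of levels $k\le k'$ are at distance at least $4^{k'}$, while their images lie in $B(o,17\cdot4^{k'})$. The maps therefore combine to a Lipschitz surjection $f:Z\to X$.

Consider a ball $B(x,r)$. The domains with $4^k\le r$ all lie in one Euclidean ball of radius $Cr$. If $k\ge1$, $4^k>r$, and $\overline{Q_{k,j}}$ meets $B(x,r)$, then
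$$2\cdot4^k\le|x-o|\le18\cdot4^k.$$
This holds for at most two values of $k$. Counting level $0$ as well, at most $3N$ further domains contribute to the preimage, and $f$ is regular on each of them. Hence $f$ is regular.

Conversely, let $X$ be any $d$-regular space, and let $f:Z\to X$ be a regular surjection with constant $C'$. Each ball $B(x,r)$ is the union of at most $C'$ images under $f$ of subsets of Euclidean balls of radius $r$. One of these images has measure at least $\mu(B(x,r))/C'$. So $X$ is UR. ∎

## 5. Proof of Theorem C

In this section, constants depend only on $d$ and the constant of $f$. Assume $\Omega=\mathbb R^d\setminus Z$ is nonempty.

We will extend $f$ piecewise affinely. Each simplex of size about $s$ will be mapped bi-Lipschitzly into a hyperplane on which some coordinate is an *odd* multiple of $s$. This keeps simplices of many different sizes from crowding near one point of the target, and it is the reason no extra dimension is needed.

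Let $D(x)=\operatorname{dist}(x,Z)$. Choose a nearest point $p(x)\in Z$, and put $u=f\circ p$. Then $u=f$ on $Z$, and
$$|u(x)-u(x')|\le C\big(D(x)+|x-x'|+D(x')\big). \tag{5.1}$$

**The triangulation.** Take a Whitney triangulation $\mathcal K$ of $\Omega$. This is a locally finite triangulation whose $d$-simplices $\sigma$ satisfy
$$\operatorname{inradius}\sigma\approx\operatorname{diam}\sigma\approx D(x)\qquad(x\in\sigma). \tag{5.2}$$
The standard construction triangulates the minimal faces of the dyadic Whitney cubes in order of increasing dimension, by coning from their centres. Touching Whitney cubes have comparable sizes, so only finitely many shapes occur up to similarity.

Barycentric subdivision preserves (5.2), with new constants. After one such subdivision, we may assume that each vertex $v$ of $\mathcal K$ has a colour $j(v)\in\{0,\dots,d\}$, and that the vertices of each simplex have distinct colours. (Colour the barycentre of a face by the dimension of that face.) Let $\mathcal K'$ be the barycentric subdivision of this coloured triangulation.

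**The extension.** Since $\dim Y\ge d+1$, Auerbach's lemma and Hahn–Banach give unit vectors $e_0,\dots,e_d\in Y$ and norm-one functionals $e_0^*,\dots,e_d^*$ with $e_j^*(e_k)=\delta_{jk}$. For $y\in Y$ write $y_j=e_j^*(y)$. When $Y=\mathbb R^n$, these can be any $d+1$ of the usual coordinates.

For each vertex $v$ of $\mathcal K$, let $s_v$ be the integer power of $2$ with $s_v\le D(v)<2s_v$. Choose an odd multiple $c_v$ of $s_v$ with $|c_v-u_{j(v)}(v)|\le s_v$. By (5.1) and (5.2), there is $C_2$ such that
$$|c_v-u_{j(v)}(w)|\le C_2D(w) \tag{5.3}$$
whenever $v$ and $w$ lie in a common simplex of $\mathcal K$.

Each vertex $w$ of $\mathcal K'$ is the barycentre of a simplex $T$ of $\mathcal K$. Define
$$g(w)=u(w)+\sum_{v\text{ a vertex of }T}\big(c_v-u_{j(v)}(w)\big)e_{j(v)}+(C_2+1)D(w)\sum_{j\text{ not a colour of }T}e_j.$$
Extend $g$ affinely over the simplices of $\mathcal K'$, and put $g=f$ on $Z$.

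By (5.1)–(5.3), $g$ is $C$-Lipschitz on each simplex, and
$$|g(x)-u(x)|\le CD(x)\qquad(x\in\mathbb R^d). \tag{5.4}$$
If the segment $[x,x']$ lies in $\Omega$, the bound on simplices gives $|g(x)-g(x')|\le C|x-x'|$. If it meets $Z$, then $D(x)+D(x')\le|x-x'|$, and the same estimate follows from (5.1) and (5.4). So $g$ is Lipschitz.

**The map on one simplex.** A $d$-simplex $\sigma$ of $\mathcal K'$ has vertices $w_0,\dots,w_d$, where $w_i$ is the barycentre of $[v_0,\dots,v_i]$ and $[v_0,\dots,v_d]$ is a simplex of $\mathcal K$. Put $j_k=j(v_k)$. The definition of $g$ and (5.3) give
$$g_{j_k}(w_i)=c_{v_k}\quad(k\le i),\qquad g_{j_k}(w_{k-1})\ge c_{v_k}+D(w_{k-1})\quad(1\le k\le d). \tag{5.5}$$
Hence the matrix
$$\big(g_{j_k}(w_{i-1})-g_{j_k}(w_d)\big)_{1\le i,k\le d}$$
is triangular. Its diagonal entries are at least $C^{-1}\operatorname{diam}\sigma$, and all its entries are at most $C\operatorname{diam}\sigma$ in absolute value. So its inverse has norm at most $C/\operatorname{diam}\sigma$. Expanding $x-x'$ in the vectors $w_{i-1}-w_d$, we obtain
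$$|x-x'|\le C|g(x)-g(x')|\qquad(x,x'\in\sigma). \tag{5.6}$$

Put $s(\sigma)=s_{v_0}\approx\operatorname{diam}\sigma$ and $j(\sigma)=j_0$. The case $k=0$ of (5.5) shows that
$$g_{j(\sigma)}\text{ is constant on }\sigma\text{, and its value is an odd multiple of }s(\sigma). \tag{5.7}$$

**Preimages of balls.** Fix $B=B(y,r)\subset Y$. Choose $C_3$ so that $D\le C_3s(\sigma)$ on every $d$-simplex $\sigma$ of $\mathcal K'$. For $s\ge r$, put
$$\Sigma_s=\{x\in g^{-1}(B):D(x)\le C_3s\}.$$
If $x\in\Sigma_s$, then $|x-p(x)|\le C_3s$, and $p(x)\in f^{-1}(B(y,Cs))$ by (5.4). Since $f$ is regular,
$$\Sigma_s\text{ is covered by }C\text{ balls of radius }s. \tag{5.8}$$
Taking $s=2r$ covers the part of $g^{-1}(B)$ that lies in $Z$ or in simplices with $s(\sigma)\le2r$.

It remains to consider the $d$-simplices $\sigma$ that meet $g^{-1}(B)$ and have $s(\sigma)>2r$. For each fixed value of $s(\sigma)$ there are at most $C$ of them, by (5.8), (5.2) and a comparison of volumes.

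Moreover, at most $d+1$ values of $s(\sigma)$ occur. Otherwise two of these simplices would satisfy $j(\sigma)=j(\sigma')=j$ and $s(\sigma)<s(\sigma')$. By (5.7), the interval $[y_j-r,y_j+r]$ would then contain both an odd and an even multiple of $s(\sigma)$. This is impossible, since $s(\sigma)>2r$.

Thus there are at most $C$ such simplices in all. By (5.6), each meets $g^{-1}(B)$ in a set of diameter at most $Cr$. Therefore $g$ is regular. ∎

## 6. Proofs of Theorem A and Corollary D

*Proof of Theorem A.* Let $E$ be a UR subset of a real Banach space $Y$ with $\dim Y>d$. Theorem B gives a regular surjection $f:Z\to E$. It is also regular as a map into $Y$, because a ball of $Y$ that meets $E$ lies in a ball of twice the radius centred on $E$. Theorem C extends it to a regular map $g:\mathbb R^d\to Y$.

Conversely, suppose $E\subset g(\mathbb R^d)$ with $g$ regular. The restriction of $g$ to the closed set $g^{-1}(E)$ is a regular surjection onto $E$. So $E$ is UR by Theorem B. ∎

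*Proof of Corollary D.* Let $f$ be as in Theorem B, and let $B$ be a ball of radius $r$. Write $f^{-1}(B)$ as a union of $N\le C$ compact sets, each contained in a ball of radius $r$. Translate these sets so that they lie in a cube of side $3Nr$, at mutual distance at least $r$. Since $\operatorname{diam}B\le2r$, the translated copies of $f$ combine to a $C$-Lipschitz map onto $B$. Rescaling the domain proves the first assertion.

For the second assertion, take $r=\operatorname{diam}E$, extend the map to the whole cube by Kirszbraun's theorem, and rescale. ∎

## References

[B19] M. Badger, *Generalized rectifiability of measures and the identification problem*, Complex Anal. Synerg. 5 (2019); arXiv:1803.10022.

[B26] M. Badger, *Rectifiable measures in Ahlfors regular spaces: endpoint constructions*, arXiv:2611.14313.

[BS] M. Badger and R. Schul, *Square packings and rectifiable doubling measures*, Discrete Analysis (2025).

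[BaK] R. Balka and T. Keleti, *Lipschitz images and dimensions*, Adv. Math. 446 (2024).

[BSS] R. Basu, V. Sidoravicius and A. Sly, *Bi-Lipschitz expansion of measurable sets*, arXiv:1411.5673.

[BHS] D. Bate, M. Hyde and R. Schul, *Uniformly rectifiable metric spaces: Lipschitz images, bi-lateral weak geometric lemma and corona decompositions*, arXiv:2306.12933.

[BuK] D. Burago and B. Kleiner, *Separated nets in Euclidean space and Jacobians of biLipschitz maps*, Geom. Funct. Anal. 8 (1998).

[D88] G. David, *Opérateurs d'intégrale singulière sur les surfaces régulières*, Ann. Sci. École Norm. Sup. 21 (1988).

[DS91] G. David and S. Semmes, *Singular integrals and rectifiable sets in $\mathbb R^n$: Au-delà des graphes lipschitziens*, Astérisque 193 (1991).

[DS93] G. David and S. Semmes, *Analysis of and on uniformly rectifiable sets*, Math. Surveys Monogr. 38, Amer. Math. Soc., 1993.

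[DT] G. David and T. Toro, *Reifenberg parameterizations for sets with holes*, Mem. Amer. Math. Soc. 215 (2012); arXiv:0910.4869.

[DPR] G. De Philippis and F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016).

[FK] J. Fischer and O. Kneuss, *Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ data*, arXiv:1408.1587.

[HVV] M. Hyde, M. Villa and I. Y. Violo, *Any uniformly rectifiable set is contained in a set with Poincaré inequality*, arXiv:2611.03153.

[KRS] A. Käenmäki, T. Rajala and V. Suomala, *Existence of doubling measures via generalised nested cubes*, Proc. Amer. Math. Soc. 140 (2012).

[KS] J. Krandel and R. Schul, *Iterating the Big-Pieces operator and larger sets*, Bull. Lond. Math. Soc. 54 (2022).

[McM] C. T. McMullen, *Lipschitz maps and nets in Euclidean space*, Geom. Funct. Anal. 8 (1998).

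[Sch] R. Schul, *Bi-Lipschitz decomposition of Lipschitz functions into a metric space*, Rev. Mat. Iberoam. 25 (2009); arXiv:math/0702630.
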